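\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Czero}{\mathcal{C}_0}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Linear Network Coding Capacity in Characteristic Zero\\ Cannot Be Approximated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
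The linear capacity of a network in characteristic zero is the supremum of the rates that linear codes of one fixed block size attain over finite fields of infinitely many characteristics. We prove the following for every $\epsilon\in(0,1)$.
\begin{itemize}
\item[(i)] No algorithm distinguishes networks that have a rate-one linear solution with integer coefficients, and hence over every ring, from networks whose linear capacity in characteristic zero is at most $\epsilon$. So this capacity cannot be approximated within any constant factor.
\item[(ii)] The block size needed to exceed rate $\epsilon$ has no computable bound, and no effective family of converse bounds determines this capacity within a constant factor.
\item[(iii)] Some network has linear capacity $1$ over every finite ring, but at most $\epsilon$ in characteristic zero.
\end{itemize}
The main step is an analogue of $\mathrm{MIP}^*=\mathrm{RE}$ for complex matrices in the rank metric, proved without using that theorem. Approximability in one fixed positive characteristic remains open.
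\end{abstract}

\section{Introduction}

The linear capacity of a network is the best rate that linear codes can approach when block sizes are unrestricted. Connelly and Zeger \cite{CZ} determined which features of a finite alphabet affect it. Finite rings and modules do no better than finite fields, and for a field only the characteristic matters. What remains is to find the number. Codes give lower bounds, linear rank inequalities give upper bounds \cite{DFZ-Rank}, and in many examples the two meet.

A basic question is whether they can always be brought close together, that is, whether some algorithm approximates the linear capacity of a given network. The undecidability results of \cite{KY1,KY2,Li,Yashfe} do not answer this. They concern exact solvability or exact equality with a threshold, which can be undecidable even for a quantity that is computable to any precision. We show that in characteristic zero there is no approximation algorithm, for any constant factor. The same holds for the best rate of a linear code that must work over every finite ring.

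A second question is whether characteristic zero is the limit of large characteristics. This is true for each fixed block size. We show that it is false for capacity, by an arbitrarily large factor.

We do not settle the first question over a single finite field. Our converse uses positive definite matrices, and so it needs characteristic zero.

\subsection{Network Coding Model}

We use the model of \cite{CZ}. A \emph{network} is a finite directed acyclic multigraph in which some nodes generate messages and some nodes demand messages. In a \emph{$(k,n)$ linear code} over a ring $R$, messages lie in $R^k$, edges carry vectors in $R^n$, and all edge and decoding functions are given by matrices over $R$. The code is a \emph{solution} if all demands are met, and its \emph{rate} is $k/n$. The \emph{linear capacity} $\mathcal C_{lin}(\N,R)$ is the supremum of the rates of linear solutions. Write $\Z_m=\Z/m\Z$, with $\Z_0=\Z$. A solution over $\Z$ gives a solution with the same block sizes over every ring and every module.

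Put $\Czero(\N)=\mathcal C_{lin}(\N,\C)$. For fixed $(k,n)$, a linear solution is a zero of a system of integer polynomials. By the Nullstellensatz, there is one over $\C$ if and only if there is one over a number field, if and only if there are solutions over finite fields of infinitely many characteristics. A solution over a number field of degree $t$ gives a $(tk,tn)$ solution over $\mathbb Q$. Hence $\Czero(\N)$ is the linear capacity over every field of characteristic zero, and
$$\Czero(\N)=\sup\{k/n:\ \N\text{ has $(k,n)$ linear solutions in infinitely many prime characteristics}\}.$$

For $d\times d$ complex matrices, $\tau$ is the trace divided by $d$ and $\rk$ is the rank divided by $d$. We write $\|x\|_2=\tau(x^*x)^{1/2}$, and $\|x\|$ is the operator norm. Projections are orthogonal. For Hermitian $y$, the spectral projection onto eigenvalues above $t$ is $\chi(y>t)$, and $y_+$ is the positive part. All numerical inputs to algorithms are rational.

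\subsection{Related Work}

Dougherty, Freiling, and Zeger \cite{DFZ} showed that linear capacity can depend on the characteristic and can be less than capacity. K\"uhne and Yashfe proved that multilinear \cite{KY1} and almost multilinear \cite{KY2} representability of matroids are undecidable. Li \cite{Li} proved that network solvability is undecidable, and Yashfe \cite{Yashfe} did the same for membership in the closed entropic cone. K\"uhne, Pendavingh, and Yashfe \cite{KPY} found a matroid that is multilinear in infinitely many characteristics but not in characteristic zero. Theorem~\ref{thm:limit} gives a separation of this kind for capacity.

Undecidability with a gap is known for quantum strategies \cite{JNVWY} and for permutation strategies \cite{BCLV}. Those theorems do not apply to linear codes, whose matrices need not be unitary and whose errors are measured by rank. We do not use them. Our only undecidability input is a theorem of Slobodskoi \cite{Slob}.

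Several ideas below come from earlier work. Section~\ref{sec:networks} combines von Staudt constructions (as in \cite{KPY}), the index coding construction of \cite{ESG}, and the product technique of \cite{BKL,BC}. The angle estimates in Section~\ref{sec:groups} are those of \cite{DJ,EJ}. Section~\ref{sec:unitary} adapts the spectral fixed point method of \cite{Wang,Zuk}. Section~\ref{sec:blocks} is a matrix version of Kun's expander decomposition \cite{Kun}. Closely related rigidity statements underlie the recent constructions of non-hyperlinear groups (see \cite{AT} and \cite[Appendix A]{FSS}), and we claim no priority for that step. The principle that approximate symmetries of an expander form an exact finite object is due to Kun and Thom \cite{KT}. We realize it using the self-correction of Blum, Luby, and Rubinfeld \cite{BLR}.

\subsection{Main Results}

In Section~\ref{sec:networks}, we convert systems of matrix equations into networks, so that a gap in rank becomes an arbitrarily large gap in capacity (Theorem~\ref{thm:network}). Section~\ref{sec:groups} introduces the groups of elementary matrices whose relations will be our equations.

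The next three sections repair an approximate solution. In Section~\ref{sec:unitary}, we replace errors of small rank by small errors between unitary matrices (Theorem~\ref{thm:unitary}). In Section~\ref{sec:blocks}, we pass to a piece with no almost invariant subspaces (Lemma~\ref{lem:block}). In Section~\ref{sec:modules}, we extract from that piece a finite module in which the relations hold exactly (Theorem~\ref{thm:module}).

In Section~\ref{sec:capacity}, we deduce undecidability with a gap for matrix equations (Theorem~\ref{thm:equations}) and for linear capacity (Theorem~\ref{thm:main}). We then separate characteristic zero from all finite rings at once (Theorem~\ref{thm:limit}).

\section{Networks from Matrix Equations}\label{sec:networks}

A \emph{system} $\Sy$ is a finite list of integer polynomials in non-commuting variables. A \emph{solution} is a tuple of square matrices of a common positive size at which they all vanish. A \emph{$\delta$-solution} is a tuple of complex matrices at which each polynomial has $\rk\le\delta$.

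An \emph{index problem} $\I$ is a finite set of messages and a finite set of receivers $(w,K)$, each wanting a message $w$ and knowing a set $K$ of other messages. A \emph{$(k,N)$ code} is a linear map from messages of length $k$ to a broadcast of length $N$, from which every receiver linearly recovers what it wants. Over a field, this says that each kernel vector that vanishes on $K$ also vanishes on $w$. Let $\beta(\I)$ be the infimum of $N/k$ over complex codes.

\begin{lemma}\label{lem:index}
From a system $\Sy$ one can compute an index problem $\I$ and integers $b,C\ge1$ such that:
\begin{itemize}
\item[(a)] a $d\times d$ solution of $\Sy$ over $\Z_m$ gives a $(d,bd)$ code for $\I$ over $\Z_m$;
\item[(b)] if $\beta(\I)<b+\delta$, then $\Sy$ has a $C\delta$-solution.
\end{itemize}
\end{lemma}
\begin{proof}
By adding variables, assume that each equation has the form $A_4=A_3-A_1A_2$, where each $A_i$ is a variable or one of the symbols $0,1$. This changes rank errors by a computable factor. Also include $0=A-A\cdot1$ and $0=A-1\cdot A$ for every variable or symbol $A$.

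The messages are $x_1,x_2,x_3$ and a set of $b$ \emph{points}. There are points $P_A,Q_A,S_A$ for each $A$, and a point $T$ for each equation. Write $y\leftarrow K$ for the receiver $(y,K)$. Every point $y$ has a receiver $y\leftarrow x_1,x_2,x_3$. The other receivers are
\begin{gather*}
P_A\leftarrow x_1,x_2\qquad Q_A\leftarrow x_2,x_3\qquad S_A\leftarrow x_1,x_3\\
x_1\leftarrow P_A,x_2\qquad x_2\leftarrow Q_A,x_3\qquad x_1\leftarrow S_A,x_3\\
S_0\leftarrow x_1\qquad x_2\leftarrow P_1,x_1\qquad x_3\leftarrow Q_1,x_2
\end{gather*}
and, for each equation $A_4=A_3-A_1A_2$,
$$x_1\leftarrow T,x_2,x_3\qquad T\leftarrow P_{A_1},x_3\qquad T\leftarrow S_{A_3},x_2\qquad S_{A_4}\leftarrow T,Q_{A_2}.$$

For (a), give the points $P_A,Q_A,S_A,T$ the linear forms $x_1+Ax_2$, $x_2+Ax_3$, $x_1+Ax_3$, and $x_1+A_1x_2+A_3x_3$. Call the form of $y$ by the name $f_y$, and put $f_{x_i}=x_i$. For each receiver $y\leftarrow K$, the form $f_y$ is a linear function of the forms indexed by $K$. So broadcasting $y-f_y(x)$ for all points $y$ is a code.

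For (b), take a $(k,N)$ code with $N<(b+\delta)k$. Its kernel has dimension above $(3-\delta)k$ and projects injectively to the coordinates $x_1,x_2,x_3$. It is therefore the graph of linear forms $f_y$ on a subspace of $\C^{3k}$ of codimension below $\delta k$. Extend the forms to $\C^{3k}$, and write $\equiv$ for equality up to rank $O(\delta k)$. Each receiver $y\leftarrow K$ gives $f_y\equiv\sum_{z\in K}M_zf_z$ for some matrices $M_z$.

A matrix with an approximate left inverse is $\equiv$ an invertible matrix. So after multiplying each form by an invertible matrix, we may assume
$$f_{P_A}\equiv x_1+p_Ax_2,\qquad f_{Q_A}\equiv x_2+q_Ax_3,\qquad f_{S_A}\equiv x_1+s_Ax_3,$$
where $s_0\equiv0$, the matrices $p_1,q_1$ are invertible, and the coefficient of $x_1$ in each $f_T$ is $\equiv1$. Comparing coefficients gives $f_T\equiv x_1+p_{A_1}x_2+s_{A_3}x_3$, and then $s_{A_4}\equiv s_{A_3}-p_{A_1}q_{A_2}$. The added equations give $s_A\equiv p_Aq_1\equiv p_1q_A$. Hence the matrices $\tilde A=s_A(p_1q_1)^{-1}$ satisfy $\tilde0\equiv0$, $\tilde1\equiv1$, and $\tilde A_4\equiv\tilde A_3-\tilde A_1\tilde A_2$.
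\end{proof}

Let $\I$ and $\I'$ have message sets $M$ and $M'$. The \emph{product} $\I\circ\I'$ has message set $M\times M'$. For each pair of receivers $(w,K)$ and $(w',K')$, it has a receiver that wants $(w,w')$ and knows $(K\times M')\cup(\{w\}\times K')$.

\begin{lemma}\label{lem:product}
A $(k,bk)$ code for $\I$ and a $(k',b'k')$ code for $\I'$ over $\Z_m$ give a $(kk',bb'kk')$ code for $\I\circ\I'$. Moreover, $\beta(\I\circ\I')\ge\beta(\I)\beta(\I')$.
\end{lemma}
\begin{proof}
For the first claim, encode each row $\{a\}\times M'$ with the code for $\I'$, and encode the results with the code for $\I$.

For the second, take a complex $(k,N)$ code for the product, and let $V_a$ be the space of values of row $a$. For a receiver $(w,K)$ of $\I$, consider the kernel vectors that vanish on $K\times M'$. Their components in $V_w$ form the kernel of a code for $\I'$, which has codimension at least $k'=\lceil\beta(\I')k\rceil$. Choose generic subspaces $V'_a\subseteq V_a$ of dimension $k'$. They meet these finitely many kernels trivially. The restriction of the code to $\bigoplus V'_a$ is then a $(k',N)$ code for $\I$, so $N\ge\beta(\I)k'$.
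\end{proof}

\begin{theorem}\label{thm:network}
From a system $\Sy$ and $\delta,\epsilon>0$ one can compute a network $\N$ such that:
\begin{itemize}
\item[(a)] if $\Sy$ has a solution over $\Z_m$, then $\N$ has a rate-one linear solution over $\Z_m$;
\item[(b)] if $\Sy$ has no $\delta$-solution, then $\Czero(\N)\le\epsilon$.
\end{itemize}
The linear capacity of $\N$ is at most $1$ over every field and every finite ring.
\end{theorem}
\begin{proof}
Take $\I,b,C$ from Lemma~\ref{lem:index}, and choose $t$ with $(b/(b+\delta/C))^t\le\epsilon$. Consider the $t$-fold product of $\I$. Give each message its own source, with one edge to a node $u$ and one edge to each receiver that knows it. Join $u$ to a node $v$, and $v$ to each receiver, by $b^t$ parallel edges.

Part (a) follows from Lemmas~\ref{lem:index} and \ref{lem:product}. A $(k,n)$ solution gives a $(k,b^tn)$ index code, so in case (b) we have $b^tn/k\ge(b+\delta/C)^t$. Finally, a wanted message must cross the single edge from its source to $u$, so $k\le n$.
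\end{proof}

\section{Groups of Elementary Matrices}\label{sec:groups}

Fix a prime $\ell>10^{14}$ and put $\lambda=\ell^{-1/2}$. This prime is auxiliary and is unrelated to the coding alphabet. Let $\T$ be a free associative algebra over $\F_\ell$ with finitely many generators, and let $L$ be the span of $1$ and the generators. For $1\le i\ne j\le12$ and $r\in\T$, let $x_{ij}(r)$ be the $12\times12$ identity matrix with $r$ added in position $(i,j)$. These matrices generate a group $E$. They are additive in $r$, the matrices $x_{ij}(r)$ and $x_{pq}(r')$ commute if $j\ne p$ and $i\ne q$, and
\begin{equation}\label{eq:steinberg}
x_{ij}(r)x_{jk}(r')=x_{ik}(rr')\,x_{jk}(r')\,x_{ij}(r)\qquad(i,j,k\text{ distinct}).
\end{equation}

The \emph{letters} are the $x_{ij}(r)$ with $0\ne r\in L$. They generate $E$, and no letter is its own inverse. A word in the letters is \emph{trivial} if its product is the identity, which is decidable. An assignment $X$ of matrices to letters extends multiplicatively to words. A \emph{unitary assignment} $U$ takes unitary values and satisfies $U(g^{-1})=U(g)^{-1}$.

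\subsection{Spectral Gaps}

\begin{lemma}\label{lem:angle}
Let elementary abelian $\ell$-groups $K,K'$ generate a finite group whose commutators are central. In a unitary representation, let $p,p',p''$ project onto the vectors fixed by $K$, by $K'$, and by both. Then $\|pp'-p''\|\le\lambda$.
\end{lemma}
\begin{proof}
We may assume the representation is irreducible, so that commutators act as scalars. If these scalars are all $1$, then $pp'=p''$. Otherwise $p''=0$. In that case $pyp=0$ for $y\in K'$ unless $y$ commutes with $K$ in the representation, and such $y$ form a proper subgroup of $K'$. Hence $\|pp'\|^2=\|pp'p\|\le1/\ell$.
\end{proof}

A \emph{pattern} $\Theta$ is a non-empty set of at most $22$ pairs $(i,j)$ with $i\ne j$ that never contains both $(i,j)$ and $(j,i)$. For $e=(i,j)$, put $K_e=x_{ij}(L)$. The \emph{letters of $\Theta$} are the letters in the groups $K_e$ with $e\in\Theta$. Let $\Phi_\Theta$ be the average of a uniform element of $K_e$, for a uniform $e\in\Theta$.

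\begin{lemma}\label{lem:gap}
Consider a unitary representation of the group generated by the letters of $\Theta$. For $\Theta'\subseteq\Theta$, let $p_{\Theta'}$ project onto the vectors fixed by the letters of $\Theta'$.
\begin{itemize}
\item[(a)] The spectrum of $1-\Phi_\Theta$ lies in $\{0\}\cup[1/44,1]$, and its kernel is the range of $p_\Theta$.
\item[(b)] If $\Theta',\Theta''\subseteq\Theta$ each have at most $11$ elements, then $\|p_{\Theta'}p_{\Theta''}-p_{\Theta'\cup\Theta''}\|\le\mu$, where $\mu=10^{-4}$.
\end{itemize}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:angle} applies to any two of the groups $K_e$. With $q_e=1-p_e$, it gives $(q_e+q_{e'})^2\ge(1-\lambda)(q_e+q_{e'})$, that is, $q_eq_{e'}+q_{e'}q_e\ge-\lambda(q_e+q_{e'})$. So $\Delta=\sum_eq_e$ satisfies $\Delta^2\ge(1-21\lambda)\Delta\ge\Delta/2$. This proves (a).

For (b), let $\Pi$ be a product of at most $22$ projections $p_e$, and let $\Theta_1$ be the set of pairs that occur. Any two $p_e$ commute up to $2\lambda$, so $\|q_e\Pi\|\le44\lambda$ for $e\in\Theta_1$. If $p_{\Theta_1}\xi=0$, then $p_{\Theta_1}\Pi\xi=0$, and the bound on $\Delta$ gives $\|\Pi\xi\|^2\le2\sum_{e\in\Theta_1}\|q_e\Pi\xi\|^2$. Thus $\|\Pi-p_{\Theta_1}\|\le300\lambda$. Apply this to a product for $\Theta'$, a product for $\Theta''$, and their concatenation. The total error is at most $900\lambda<\mu$.
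\end{proof}

A unitary assignment $U$ acts on matrices by conjugation. Then $\Phi_\Theta$ acts as an average of conjugations, and we put
$$\partial_\Theta x=\langle(1-\Phi_\Theta)x,x\rangle=\tfrac12\,\Ex\,\|[U(g),x]\|_2^2 .$$
The next lemma is an effective form of Lemma~\ref{lem:gap}(a) for assignments that satisfy the relations only approximately.

\begin{lemma}\label{lem:smooth}
From $\Theta$ and $\beta>0$ one can compute integers $k,C$ and a finite set $\R$ of trivial words in the letters of $\Theta$ such that the following holds. For every unitary assignment and every matrix $x$, the matrix $y=\Phi_\Theta^kx$ satisfies
$$\partial_\Theta y\le e(x),\qquad\|x-y\|_2^2\le44\,\partial_\Theta x+e(x),$$
where $e(x)=\beta\|x\|_2^2+C\sum_{v\in\R}\|[U(v),x]\|_2^2$.
\end{lemma}
\begin{proof}
Write $\Phi=\Phi_\Theta$, and choose $k$ with $(43/44)^{2k}\le\beta/4$. By Lemma~\ref{lem:gap}(a), both
$$\beta/4-\Phi^{2k}(1-\Phi)\qquad\text{and}\qquad44(1-\Phi)-(1-\Phi^k)^2$$
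are positive semidefinite in every unitary representation. For any such element $a$ of a complex group algebra, $a+\beta/4$ is a finite sum $\sum\xi_i^*\xi_i$ (see \cite{Ozawa}). By search, we find $\xi_i$ with Gaussian rational coefficients for which this identity holds up to $\ell^1$-error below $\beta/4$.

Lift the identity to words. This adds finitely many multiples of differences $v_1-v_2$ with $v=v_2^{-1}v_1$ trivial. Each satisfies $|\langle(v_1-v_2)x,x\rangle|\le\|[U(v),x]\|_2\|x\|_2$. By the arithmetic-geometric mean inequality, $\langle ax,x\rangle\ge-\frac34\beta\|x\|_2^2-C\sum_v\|[U(v),x]\|_2^2$ for a computable $C$.
\end{proof}

\subsection{The Subgroups}

Put $I=\{1,2,3,4\}$. For $A\subseteq I$, define
\begin{align*}
\Theta_A&=\{(5,6),(6,7),(7,5)\}\cup\{(i,5):i\in I\}\cup\{(6,i):i\in I\setminus A\},\\
\Theta_\Lambda&=\{(8,9),(9,10),(10,8),(9,11)\}\cup\{(i,8):i\le7\},\qquad\Theta_G=\Theta_\varnothing\cup\Theta_\Lambda .
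\end{align*}
These are patterns. Let $\Gamma_A$, $\Lambda$, and $G$ be the groups generated by their letters, and put $\Gamma=\Gamma_\varnothing$. By \eqref{eq:steinberg}, the letters on a directed triangle generate all $x_{ij}(r)$, $r\in\T$, with $i,j$ on that triangle. It follows that
$$\Gamma_A=\langle x_{ij}(r):i,j\le7,\ j\notin A\rangle,\qquad\Lambda=\langle x_{ij}(r):i\le10,\ 8\le j\le11\rangle,$$
with $r$ ranging over $\T$. The group $\Gamma$ normalizes $\Lambda$, and $G=\Gamma\Lambda$. For $i\in I$, the element $x_{i,11}(r)$ is central in $\Lambda$ and commutes with $\Gamma_{\{i\}}$.

For each $g\in G$, we fix the first word in the letters of $\Theta_G$ that represents it. We use this word whenever an assignment is evaluated at $g$.

\section{From Rank Errors to Unitary Matrices}\label{sec:unitary}

An error of small rank can have arbitrarily large norm. We therefore compare inner products using a bounded quantity. For positive definite $a,b$, put
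$$T(a,b)=2a^{1/2}(a+b)^{-1}a^{1/2}-1 .$$
This matrix is Hermitian, has norm at most $1$, and is conjugate by $a^{1/2}$ to $(a+b)^{-1}(a-b)$. Hence $\tau(T(a,b)T(a,c))$ is unchanged when $a,b,c$ are all replaced by their images under $h\mapsto g\cdot h=ghg^*$. Also $\|T(a,b)\|_2=\|T(b,a)\|_2$. The following lemma says that the angles of a triangle are acute on average.

\begin{lemma}\label{lem:triangle}
For positive definite $a,b,c$, with sums taken over cyclic shifts,
$$\sum\|T(a,b)\|_2^2\le68\sum\tau\big(T(a,b)T(a,c)\big).$$
Moreover, $\|T(a,c)\|_2\le C(\|T(a,b)\|_2+\|T(b,c)\|_2)$ for an absolute constant $C$.
\end{lemma}
\begin{proof}
Assume $a+b+c=1$, and put $a'=b+c$, $b'=a+c$, $c'=a+b$. Let $Y=\sum\|(3a-1)_+\|_2^2$. We use the fact that $x\le y$ implies $\|x_+\|_2\le\|y\|_2$ for Hermitian $x,y$.

We first bound the right side from below. The form $q_a(x,y)=\operatorname{Re}\tau(c'^{-1}xb'^{-1}y)$ is symmetric on Hermitian matrices. Writing $q_a(x)=q_a(x,x)$, we have
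$$2\tau(T(a,b)T(a,c))=2q_a(a-b,a-c)=q_a(a-b)+q_a(a-c)-q_a(b-c).$$
Sum cyclically and collect the terms in $x=a-b=b'-a'$. We have
$$\tau(a'^{-1}xb'^{-1}x)=\tau\big((a'+b')^{-1}x(a'^{-1}+b'^{-1})x\big),$$
as one sees by reducing to $a'+b'=1$, where all the matrices commute. Since $c'=1-c$ and $a'+b'=1+c$, the collected terms equal
$$\tau\Big(\big((1-c)^{-1}-(1+c)^{-1}\big)\,x(a'^{-1}+b'^{-1})x\Big)\ge2\tau\big(cx(a'^{-1}+b'^{-1})x\big).$$
Regrouping gives
$$\sum\tau(T(a,b)T(a,c))\ge\sum\Big(\|c^{1/2}(a-b)a'^{-1/2}\|_2^2+\|b^{1/2}(a-c)a'^{-1/2}\|_2^2\Big).$$
The block row $a'^{-1/2}(c^{1/2}\ \ b^{1/2})$ has norm $1$. So each summand is at least the squared $2$-norm of
$$a'^{-1/2}\big(c(a-b)+b(a-c)\big)a'^{-1/2}=\frac{3a-1}2+\frac12a'^{-1/2}(b-c)^2a'^{-1/2}.$$
The last term is positive semidefinite. Therefore $\sum\tau(T(a,b)T(a,c))\ge Y/4$.

Now we bound the left side. Since $1-3a\le(3b-1)_++(3c-1)_+$, we have $\sum\|3a-1\|_2^2\le5Y$. Also $\sum\|3a-1\|_2^2=3\sum\|a-b\|_2^2$. The matrix $c'^{-1/2}(a-b)c'^{-1/2}$ is unitarily equivalent to $T(a,b)$. Split it using $\chi(c>2/3)$, whose trace is at most $\|(3c-1)_+\|_2^2$. This gives
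$$\|a-b\|_2^2\le\|T(a,b)\|_2^2\le9\|a-b\|_2^2+2\|(3c-1)_+\|_2^2 .$$
Hence $\sum\|T(a,b)\|_2^2\le17Y$, which proves the first claim. The same bounds give $\|T(a,c)\|_2^2\le15\sum\|a-b\|_2^2$, and the second claim follows from the triangle inequality for $\|\cdot\|_2$.
\end{proof}

\begin{theorem}\label{thm:unitary}
From a finite set $\W$ of words and $\eta>0$ one can compute $D$ and $\epsilon>0$ such that the following holds. Suppose $X$ assigns complex matrices to the letters, and $\rk(X(v)-1)\le\epsilon$ for all trivial words $v$ of length at most $D$. Then, after a simultaneous conjugation of $X$, there is a unitary assignment $U$ such that for each $v\in\W$,
$$X(v)-U(v)=A_v+B_v\qquad\text{with }\|A_v\|\le\eta\text{ and }\rk B_v\le\eta .$$
\end{theorem}
\begin{proof}
We use finitely many explicit trivial words, which determine $D$. All implied constants are computable. After a change of rank $O(\epsilon)$, assume $X(g^{-1})=X(g)^{-1}$ for each letter.

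Split the $12$ indices into blocks $I_1,I_2,I_3$ of size four. Let $K_1,K_2,K_3$ be generated by the letters in positions $I_1\times I_2$, $I_2\times I_3$, and $I_3\times I_1$. These groups generate $E$. Let $G_i$ be generated by the two groups other than $K_i$. Lemma~\ref{lem:angle} applies to each $G_i$. Fix a word for each element of each $G_i$, using the empty word for the identity.

The function $\psi(a,b)=\frac1d\big(2\log\det\frac{a+b}2-\log\det a-\log\det b\big)$ is non-negative and is invariant under $h\mapsto g\cdot h$. Its derivative at $t=0$ along $a^{1/2}e^{tx}a^{1/2}$ is $\tau(T(a,b)x)$. For independent uniform $g_i\in G_i$, consider
$$\Psi(h_1,h_2,h_3)=\sum_{i<j}\Ex\,\psi\big(X(g_i)\cdot h_i,\ X(g_j)\cdot h_j\big).$$
Positive definite matrices form a complete Riemannian manifold when the direction $x$ above has length $\|x\|_2$. Since $\Psi\ge0$, its gradient has length at most $\epsilon$ at some point $(h_1,h_2,h_3)$. At this point put
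$$T_{ij}=T\big(h_i,\ X(g_i)^{-1}X(g_j)\cdot h_j\big),\qquad\mathcal E=\sum_{i<j}\Ex\|T_{ij}\|_2^2 .$$
Then $\|\Ex T_{12}+\Ex T_{13}\|_2\le\epsilon$, and likewise at the other two indices.

Define functions on $G_1$ by $f=\Ex[T_{12}\mid g_1]$ and $f'=\Ex[T_{13}\mid g_1]$. Multiplying both $g_1$ and $g_2$ on the left by an element of $K_3$ changes $X(g_1)^{-1}X(g_2)$ by rank $O(\epsilon)$. It therefore changes $T_{12}$ by rank $O(\epsilon)$, and so by $O(\sqrt\epsilon)$ in $2$-norm. Thus $f$ is within $O(\sqrt\epsilon)$ of being $K_3$-invariant. The same holds for $f'$ and $K_2$. Lemma~\ref{lem:angle}, applied to the regular representation of $G_1$, gives
\begin{align*}
\Ex\,\tau(T_{12}T_{13})=\langle f,f'\rangle&\le\langle\Ex T_{12},\Ex T_{13}\rangle+\lambda\|f\|\|f'\|+O(\sqrt\epsilon)\\
&\le\tfrac\lambda2\big(\Ex\|T_{12}\|_2^2+\Ex\|T_{13}\|_2^2\big)+O(\sqrt\epsilon).
\end{align*}
Sum over the three indices, and apply Lemma~\ref{lem:triangle} to the matrices $X(g_i)\cdot h_i$. We get $\mathcal E\le68\lambda\mathcal E+O(\sqrt\epsilon)$, so $\mathcal E=O(\sqrt\epsilon)$.

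Conjugate $X$ so that $h_1=1$. The groups $G_i$ are finite, so the second part of Lemma~\ref{lem:triangle} gives $\|T(1,X(g)X(g)^*)\|_2^2=O(\sqrt\epsilon)$ for all $g$ in all $G_i$. Hence all but an $O(\epsilon^{1/4})$ fraction of the singular values of $X(g)$ are $1+O(\epsilon^{1/8})$. So $X(g)$ is a unitary matrix, plus a matrix of norm $O(\epsilon^{1/8})$, plus a matrix with $\rk=O(\epsilon^{1/8})$. This form is preserved by products, inverses, and changes of rank $O(\epsilon)$. Thus it holds for every letter. Choose the unitary part for one letter of each inverse pair to define $U$, and take $\epsilon$ small.
\end{proof}

\section{Expanding Blocks}\label{sec:blocks}

In this section, words are in the letters of $\Theta_G$, and $\partial=\partial_{\Theta_G}$.

\begin{definition}
Let $\W$ be a finite set of words and let $\alpha>0$. A \emph{$(\W,\alpha)$-block} is a unitary assignment $V$ such that $\|V(v)-1\|_2\le\alpha$ for all $v\in\W$, and $\partial\Pi\ge10^{-6}\tau(\Pi)$ for every projection $\Pi$ with $\alpha\le\tau(\Pi)\le1/2$.
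\end{definition}

We need two matrix inequalities. First, if $0\le y\le1$ and $t_0\ge0$, then
\begin{equation}\label{eq:coarea}
\int_{t_0}^1\partial\chi(y>t)\,dt\le\sqrt{\partial y\cdot\rk\chi(y>t_0)} .
\end{equation}
To see this, work in an eigenbasis of $y$. For a unitary $u$, the integral of $\|[u,\chi(y>t)]\|_2^2$ is at most $\frac1d\sum|y_a-y_b||u_{ab}|^2$, summed over pairs with $\max(y_a,y_b)>t_0$. By the Cauchy--Schwarz inequality, this is at most $\|[u,y]\|_2\sqrt{2\rk\chi(y>t_0)}$. Now average over $u$.

The second inequality gives a stable substitute for Gram--Schmidt orthogonalization.

\begin{lemma}\label{lem:resolvent}
Let $P_1,\dots,P_m$ be projections and let $K\ge1$. Put $R_i=(1+K\sum_{j\le i}P_j)^{-1}$, $B_i=R_{i-1}-R_i$ for $1\le i\le m$, and $B_{m+1}=R_m$. Then $\sum_i\partial B_i\le4K\sum_j\partial P_j$.
\end{lemma}
\begin{proof}
Define $R_i$ and $B_i$ for arbitrary $d\times d$ matrices $A_j$, with $A_jA_j^*$ in place of $P_j$. Let $M$ be the block row $\sqrt K(A_1\cdots A_m)$ stacked above the $md\times md$ identity. Its pseudoinverse $M^+$ has norm at most $1$. Let $W_i$ project onto the span of the first $i$ block columns, and put $W_0=0$ and $W_{m+1}=1$. The upper left $d\times d$ corner of $\hat B_i=W_i-W_{i-1}$ is $B_i$.

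Move the $A_j$ along a straight line, and put $Y=\dot MM^+$. Then $\dot W_i$ is $(1-W_i)YW_i$ plus its adjoint. With $Y_{ab}=\hat B_aY\hat B_b$, the derivative of $\hat B_i$ is therefore $\sum_{a>i}Y_{ai}-\sum_{b<i}Y_{ib}$ plus its adjoint. In Frobenius norm, the squares of these derivatives sum to at most $4\|Y\|_F^2\le4K\sum\|\dot A_j\|_F^2$. So the map $(A_j)\mapsto(B_i)$ is $2\sqrt K$-Lipschitz. Apply this to $(P_j)$ and $(uP_ju^*)$, and average over $u$.
\end{proof}

\begin{lemma}\label{lem:block}
From a finite set $\W$ of words, a word $v_0$, and $\alpha>0$, one can compute a finite set $\R$ of trivial words and $\epsilon>0$ such that the following holds. If a unitary assignment $U$ satisfies $\|U(v)-1\|_2\le\epsilon$ on $\W\cup\R$ and $\|U(v_0)-1\|_2\ge1/\ell$, then there is a $(\W,\alpha)$-block $V$ with $\|V(v_0)-1\|_2\ge1/(2\ell)$.
\end{lemma}
\begin{proof}
Put $\kappa=10^{-5}$. Let $\zeta>0$ be small in terms of $\W,v_0,\alpha,\ell$ and the number of letters, as required in Steps 3 and 4. Choose $K\ge1$ and then $\beta>0$ so that $9/K+12\sqrt{K\beta}\le\zeta/2$.

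\emph{Step 1: improving a projection.}
By Lemma~\ref{lem:smooth}, we can compute $\R$ and $\eta\in(0,1)$ with the following property. Put $Z=\sum_{v\in\W\cup\R}|U(v)-1|^2$. If $P$ is a projection of trace $r$ with $\partial P\le\kappa r$ and $\tau(PZ)\le\eta r$, then there is a projection $P'$ with
\begin{equation}\label{eq:improve}
\partial P'\le\beta r,\qquad\|P-P'\|_2^2\le400\kappa r .
\end{equation}
Indeed, $\sum_{v\in\R}\|[U(v),P]\|_2^2\le4\eta r$. So we can arrange that $y=\Phi^kP$ satisfies $\partial y\le\beta^2r/27$ and $\|y-P\|_2^2\le44.1\kappa r$. We have $0\le y\le1$ and $\tau(y)=r$. For $t\in[1/3,2/3]$, comparing eigenbases gives $\|\chi(y>t)-P\|_2\le3\|y-P\|_2$. By \eqref{eq:coarea}, one such $t$ has $\partial\chi(y>t)\le\beta r$. Note that \eqref{eq:improve} implies $\tau(P')<2r$.

Choose $\epsilon$ so that $\tau(Z)/\eta\le\zeta/2$.

\emph{Step 2: selecting small projections.}
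Put $S_0=0$. At stage $i\ge1$, define the cost of a projection $P$ by
$$c_i(P)=\partial P+\tau(PS_{i-1})+\tau(PZ)/\eta .$$
Call $P\ne0$ \emph{admissible} if $c_i(P)\le\kappa\tau(P)$. If there is such a $P$, choose one, $P_i$, of least trace $r_i$. Take $P_i'$ from \eqref{eq:improve}, and put $S_i=S_{i-1}+P_i'$.

With $R=(1+S_{i-1})^{-1}$, we have
$$R-(1+S_i)^{-1}=RP_i'(1+P_i'RP_i')^{-1}P_i'R\ge\tfrac12RP_i'R .$$
Also $\|(1-R)P_i\|_2^2\le\tau(P_iS_{i-1})\le\kappa r_i$, so $\|RP_i'\|_2\ge0.9\sqrt{r_i}$. Thus $\tau((1+S_i)^{-1})$ drops by at least $r_i/4$ at stage $i$. The process therefore stops after $m$ stages, with $\sum r_i\le4$, and nothing is admissible at stage $m+1$.

\emph{Step 3: averaging.}
Apply Lemma~\ref{lem:resolvent} to $P_1',\dots,P_m'$. The matrices $B_i$ are positive semidefinite and sum to $1$. For $i\le m$ we have $\rk B_i\le\tau(P_i')<2r_i$. Hence $\sum_{i\le m+1}\rk B_i\le9$, and $\sum\partial B_i\le16K\beta$. Since $B_i\le(1+KS_{i-1})^{-1}$, we also have $\tau(B_iS_{i-1})\le\rk B_i/K$.

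Put $P_{i,t}=\chi(B_i>t)$, so that $\int_0^1P_{i,t}\,dt=B_i$. By \eqref{eq:coarea} and the Cauchy--Schwarz inequality,
$$\sum_{i=1}^{m+1}\int_0^1c_i(P_{i,t})\,dt\le12\sqrt{K\beta}+9/K+\tau(Z)/\eta\le\zeta .$$
So the pairs $(i,t)$ with $c_i(P_{i,t})>\sqrt\zeta\,\tau(P_{i,t})$ contribute at most $\sqrt\zeta$ to $\sum_i\int\tau(P_{i,t})\,dt=1$. On the other hand, $\sum_i\int\|(U(v_0)-1)P_{i,t}\|_2^2\,dt\ge\ell^{-2}$. For small $\zeta$, some $P=P_{i,t}\ne0$ therefore satisfies
$$c_i(P)\le\sqrt\zeta\,\tau(P),\qquad\|(U(v_0)-1)P\|_2^2\ge\tau(P)/(2\ell^2).$$
This $P$ is admissible at stage $i$. So $i\le m$ and $\tau(P)<2r_i$.

\emph{Step 4: the block.}
For one letter $g$ of each inverse pair, let $V(g)$ be a unitary polar factor of $PU(g)P$ on the range of $P$, and put $V(g^{-1})=V(g)^*$. Then $\|U(g)P-V(g)\|_2\le2\|[U(g),P]\|_2$ for every letter. So for any word $v$,
$$\|U(v)P-V(v)\|_2=O(|v|\zeta^{1/4})\,\tau(P)^{1/2}.$$
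Together with $\tau(PZ)\le\sqrt\zeta\,\tau(P)$, this gives the required bounds on $V(v)$ for $v\in\W$ and on $V(v_0)$, after renormalizing the trace.

Suppose a projection $\Pi\le P$ with $\alpha\tau(P)\le\tau(\Pi)\le\tau(P)/2$ violates the expansion condition for $V$. Then, with respect to $U$,
$$c_i(\Pi)\le2\cdot10^{-6}\tau(\Pi)+O(\sqrt\zeta)\,\tau(P)\le\kappa\tau(\Pi).$$
So $\Pi$ is admissible at stage $i$ and has trace below $r_i$. This contradicts the choice of $P_i$.
\end{proof}

\section{Exact Modules from Blocks}\label{sec:modules}

\subsection{Columns and Self-Correction}

In this subsection, $\Gamma$ acts on the measure algebra of a probability space, preserves the measure, and has only trivial invariant events. For $A\subseteq I$, let $\FF_A$ consist of the $\Gamma_A$-invariant events, and let $\Ex_A$ be the conditional expectation. We omit braces in subscripts. Since $\Theta_A\cup\Theta_{A'}=\Theta_{A\cap A'}$, Lemma~\ref{lem:gap}(b) gives
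\begin{equation}\label{eq:indep}
\|\Ex_A\Ex_{A'}-\Ex_{A\cap A'}\|\le\mu .
\end{equation}
For distinct $i,j\in I$, put $s_{ij}=x_{ij}(1)$. If $j\notin A$, then $s_{ij}$ fixes every event in $\FF_A$. If $i,j\in A$, then $s_{ij}$ normalizes $\Gamma_A$, and so it maps $\FF_A$ to itself.

A \emph{column} is a tuple $f=(f_i)_{i\in I}$ of $\F_\ell$-valued functions in which $f_i$ is $\FF_i$-measurable. Its \emph{defect} is $\max_{i\ne j}\Pr(s_{ij}f_j\ne f_j+f_i)$. A column of defect zero is \emph{exact}.

\begin{lemma}\label{lem:columns}
If $f$ is exact and $r\in\T$, then $(rf)_i=(x_{ij}(r)-1)f_j$ does not depend on $j\in I\setminus\{i\}$. This formula makes the exact columns a left $\T$-module.
\end{lemma}
\begin{proof}
Write $D_{ij}(r)=x_{ij}(r)-1$. Applying \eqref{eq:steinberg} to $f_k$ gives
\begin{equation}\label{eq:cocycle}
D_{ij}(r)D_{jk}(r')f_k=D_{ik}(rr')f_k+D_{ik}(rr')D_{jk}(r')f_k .
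\end{equation}
With $r'=1$, this says $D_{ij}(r)f_j=D_{ik}(r)f_k$. Given a generator $x_{pq}(r'')$ of $\Gamma_i$, choose $j\in I\setminus\{i,p,q\}$. The generator commutes with $x_{ij}(r)$ and fixes $f_j$, so it fixes $(rf)_i$. Thus $rf$ is a column, and the last term of \eqref{eq:cocycle} vanishes. Hence $D_{ij}(r)(r'f)_j=((rr')f)_i$, which gives both exactness and associativity. Additivity in $r$ holds because $x_{ij}(r)$ fixes $(r'f)_i$.
\end{proof}

The next lemma shows that exact columns are isolated and that approximate columns can be repaired.

\begin{lemma}\label{lem:correct}
\textup{(a)} A non-zero exact column has a coordinate that is non-zero with probability at least $1/4$.

\textup{(b)} A column of defect $\delta\le1/100$ agrees with some exact column, in each coordinate, outside an event of probability $4\delta$.
\end{lemma}
\begin{proof}
Let $h_i,h_j$ be measurable for $\FF_i,\FF_j$, with $p=\Pr(h_i\ne0)\ge\Pr(h_j\ne0)=p'$. Suppose $s_{ij}h_j=h_j+h_i$ outside probability $\theta$. Then $p'\ge p+p'-2\Pr(h_i\ne0,\,h_j\ne0)-\theta$. So by \eqref{eq:indep},
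\begin{equation}\label{eq:dichotomy}
p\le2p^2+2\mu p+\theta .
\end{equation}
Taking $\theta=0$ proves (a).

For (b), it suffices to halve the defect while changing each coordinate with probability at most $2\delta$, since we can then iterate. Let $i,j,k\in I$ be distinct. Put $F_{jk}=(s_{jk}-1)f_k$, which is $\FF_{jk}$-measurable. Let $g_{jk}$ be a most likely value of $F_{jk}$ given $\FF_j$. Then $\Pr(g_{jk}\ne f_j)\le2\delta$. Let $B_{jk}\in\FF_j$ be the event that this value has conditional probability below $9/10$.

\emph{Step 1: $B=B_{jk}$ is very unlikely.}
We have $(s_{ik}-1)F_{jk}=(s_{jk}-1)F_{ik}$. The right side vanishes outside $N\cup s_{jk}N$, where $N=\{F_{ik}\ne f_i\}\in\FF_{ik}$. Since $s_{jk}$ fixes $B$, inequality \eqref{eq:indep} gives
$$\Pr\big(B\cap\{F_{jk}\ne s_{ik}F_{jk}\}\big)\le2\delta\Pr(B)+2\mu\sqrt{\delta\Pr(B)} .$$
The element $s_{ik}s_{ki}^{-1}s_{ik}$ is a signed transposition of $i$ and $k$, so it maps $\FF_{jk}$ to $\FF_{ji}$. Hence so does $\sigma=s_{ki}^{-1}s_{ik}\in\Gamma_j$. A real $\FF_{jk}$-measurable function $\phi$ is fixed by $s_{ki}$, and therefore
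$$\langle\phi,s_{ik}\phi\rangle=\langle\phi,\sigma\phi\rangle\le\|\Ex_j\phi\|^2+\mu\|\phi\|^2 .$$
Apply this to the indicators of $B\cap\{F_{jk}=c\}$, and sum over $c\in\F_\ell$. We get $\Pr(B\cap\{F_{jk}=s_{ik}F_{jk}\})\le(0.9+\mu)\Pr(B)$. The two bounds give $\Pr(B)\le900\mu^2\delta$.

\emph{Step 2: the $g_{jk}$ satisfy the relations.}
Put $N_{jk}=\{F_{jk}\ne g_{jk}\}\setminus B_{jk}$. This event lies in $\FF_{jk}$, has probability at most $3\delta$, and has conditional probability at most $1/10$ given $\FF_j$. Identity \eqref{eq:cocycle} used only the invariance of $f_k$. With $r=r'=1$, it reads $s_{ij}F_{jk}=s_{ik}F_{jk}+F_{ik}$. So the event
$$H=\{s_{ij}g_{jk}\ne g_{jk}+g_{ik}\}\setminus(s_{ij}B_{jk}\cup B_{jk}\cup B_{ik})$$
is contained in $s_{ij}N_{jk}\cup s_{ik}N_{jk}\cup N_{ik}$. The events $H$, $s_{ij}^{-1}H$, and $s_{ik}^{-1}H$ lie in $\FF_{ij}$. Three applications of \eqref{eq:indep} give $\Pr(H)\le0.3\Pr(H)+3\mu\sqrt{3\delta\Pr(H)}$. Hence $s_{ij}g_{jk}=g_{jk}+g_{ik}$ outside probability $\theta=2800\mu^2\delta$.

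\emph{Step 3: the choice of $k$ hardly matters.}
Let $I=\{i,j,k,k'\}$. The functions $h_i=g_{ik}-g_{ik'}$ and $h_j=g_{jk}-g_{jk'}$ are non-zero with probability at most $4\delta$. They satisfy the hypothesis of \eqref{eq:dichotomy}, in both orders, with error $2\theta$. So they are non-zero with probability at most $4\theta$. Define $f_i'=g_{ik}$, for any one choice of $k\ne i$. The column $f'$ has defect at most $9\theta\le\delta/2$.
\end{proof}

\subsection{Finite Modules}

We use the following theorem of Slobodskoi \cite{Slob}; see also \cite[Section 2]{BW}.

\begin{theorem}[Slobodskoi]\label{thm:slob}
There is a finitely presented group $J$ for which no algorithm decides whether a given word has non-identity image in some finite quotient of $J$.
\end{theorem}

Say that such a word \emph{survives}. Let the generators of $\T$ be symbols $g,\bar g$ for each generator $g$ of $J$, together with $a_1,a_2,b_1,b_2$. Words of $J$ are read as monomials, with $\bar g$ for $g^{-1}$. Let $\mathfrak r\subset\T$ consist of $g\bar g-1$, $\bar gg-1$, and $v-1$ for each relator $v$. The group $J$ acts on any $\T$-module killed by $\mathfrak r$. Let $\W_k$ consist of the trivial words of length at most $k$ in the letters of $\Theta_G$, and the words for $x_{ij}(r)$ with $i,j\in I$ and $r\in\mathfrak r$.

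Let $V$ be a unitary assignment, and let $u=(u_i)_{i\in I}$ be a tuple of unitary matrices. The \emph{error} of $u$ is the largest of the following numbers, over distinct $i,j\in I$:
\begin{gather*}
\|u_i^\ell-1\|_2,\qquad\sqrt{\partial_{\Theta_{\{i\}}}u_i},\qquad\sqrt{\partial_{\Theta_\Lambda}u_i},\qquad\|V(s_{ij})u_jV(s_{ij})^*-u_ju_i\|_2,\\
\sup_{\|y\|\le1}\Big(\|[u_i,y]\|_2-14\sqrt{\partial_{\Theta_\Lambda}y}\Big).
\end{gather*}
Tuples are multiplied coordinatewise, and $\dist(u,u')=\max_i\|u_i-u_i'\|_2$. For a generator $t$ of $\T$, put
$$(t*u)_i=V(x_{ij}(t))\,u_j\,V(x_{ij}(t))^*\,u_j^*,$$
where $j$ is the least element of $I\setminus\{i\}$. Put $\gamma=1/(10\ell)$.

\begin{theorem}\label{thm:module}
There are constants $\delta_0>0$ and $k_0$ such that the following holds in every $(\W_{k_0},1/k_0)$-block. Call a tuple \emph{good} if its error is at most $\delta_0$. Then $\dist\le\gamma$ is an equivalence relation on good tuples, and the classes form a finite $\T$-module killed by $\mathfrak r$. Its zero is the class of the identity tuple. For good $u,u',u''$ and generators $t$,
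$$[u]+[u']=[u'']\ \text{ if }\dist(uu',u'')\le\gamma,\qquad t[u]=[u'']\ \text{ if }\dist(t*u,u'')\le\gamma .$$
\end{theorem}
\begin{proof}
The constant $\delta_0$ chosen below depends only on $\ell$. Suppose that for each $k$ the conclusion fails for some $(\W_k,1/k)$-block $V_k$. Let $\mathcal M$ be the tracial ultraproduct of their matrix algebras along a non-principal ultrafilter. It is a finite von Neumann algebra, and its contractions, unitaries, and projections lift to sequences of the same kind. The $V_k$ define a unitary representation $V$ of $G$ in $\mathcal M$, with $V(x_{ij}(r))=1$ for $i,j\in I$ and $r\in\mathfrak r$. By the expansion condition, only scalars commute with $V(G)$.

Let $\mathcal B$ be the commutant of $V(\Lambda)$ in $\mathcal M$, and let $\mathcal Z$ be the center of $\mathcal B$. Since $\Gamma$ normalizes $\Lambda$, it acts on the abelian algebra $\mathcal Z$, and it fixes only the scalars. So Lemmas~\ref{lem:columns} and \ref{lem:correct} apply. Identify a column $f$ with the tuple $(e^{2\pi\sqrt{-1}f_i/\ell})_{i}$. The exact columns form a $\T$-module killed by $\mathfrak r$, with operations $uu'$ and $t*u$. By Lemma~\ref{lem:correct}(a), distinct exact columns are at distance at least $2/\ell=20\gamma$.

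Define errors in $\mathcal M$ by the same formulas. Write $\Ex_{\mathcal B}$ and $\Ex_{\mathcal Z}$ for the trace-preserving conditional expectations. Lemma~\ref{lem:gap}(a) gives $\|y-\Ex_{\mathcal B}y\|_2\le7\sqrt{\partial_{\Theta_\Lambda}y}$. Hence exact columns have error zero.

Conversely, let $u$ have error at most $\delta_0$. Then $z=\Ex_{\mathcal B}u_i$ is within $7\delta_0$ of $u_i$, and $\|[z,y]\|_2\le15\delta_0$ for every unitary $y\in\mathcal B$. The element $\Ex_{\mathcal Z}z$ is the point of least $2$-norm in the closed convex hull of the elements $yzy^*$. So it is within $22\delta_0$ of $u_i$. Projecting it onto the $\Gamma_i$-invariant elements gives a contraction in $\mathcal Z$ within $29\delta_0$ of $u_i$, again by Lemma~\ref{lem:gap}(a). Round this function to the nearest $\ell$th root of unity. We obtain a column within $O(\delta_0)$ of $u$, with defect $O(\delta_0^2)$. By Lemma~\ref{lem:correct}(b), we can fix $\delta_0$ so that every such $u$ is within $\gamma/10$ of an exact column.

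Thus every sequence of good tuples for the $V_k$ determines a unique exact column. Every exact column arises this way, because the errors of its unitary lifts tend to zero along the ultrafilter. The following statements now hold for almost all $k$, since a sequence of counterexamples would contradict the previous paragraphs.
\begin{itemize}
\item Any two good tuples are at distance at most $\gamma/2$ or at least $10\gamma$.
\item For good $u,u'$, there are good tuples within $\gamma$ of $uu'$ and of $t*u$. The classes of such tuples depend only on $[u]$, $[u']$, and $t$.
\end{itemize}
So the classes form a set $M_k$ with the stated operations, and $M_k$ is finite by compactness. The ultraproduct of the structures $M_k$ is isomorphic to the module of exact columns. Being a $\T$-module killed by $\mathfrak r$ is expressed by finitely many identities, so by \L o\'s's theorem it holds for almost all $M_k$. This is a contradiction.
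\end{proof}

\section{Linear Capacity in Characteristic Zero}\label{sec:capacity}

\subsection{Inapproximability}

We first prove the gap theorem for matrix equations.

\begin{theorem}\label{thm:equations}
There is an algorithm that, given a word $w$ of $J$, outputs a system $\Sy_w$ and $\delta_w>0$ such that:
\begin{itemize}
\item[(a)] if $w$ survives, then $\Sy_w$ has a solution in integer matrices;
\item[(b)] if $w$ does not survive, then $\Sy_w$ has no $\delta_w$-solution.
\end{itemize}
\end{theorem}
\begin{proof}
The fixed constants $\delta_0,k_0$ of Theorem~\ref{thm:module} are built into the algorithm. Put
$$r_w=1-a_1(w-1)b_1-a_2(w-1)b_2\in\T .$$
Call the words for $x_{ij}(r)$ with $i,j\in I$, $r\in\mathfrak r$, and for $x_{i,11}(r_w)$ with $i\in I$, the \emph{extra words}. Let $v_0$ be the word for $x_{1,11}(1)$. The system $\Sy_w$ has a variable $X(g)$ for each letter, and four more variables $Y_1,Y_2,Z_1,Z_2$. Its equations are $X(v)=1$ for the extra words and for all trivial words of length at most $D$, together with
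\begin{equation}\label{eq:nontrivial}
Y_1(X(v_0)-1)Z_1+Y_2(X(v_0)-1)Z_2=1 .
\end{equation}
The numbers $D$ and $\delta_w$ are chosen in the proof of (b).

(a) Let $w\ne1$ in a finite quotient $\bar J$, and let $A$ be the ring of linear operators on $\F_\ell[\bar J]$. The operator $w-1$ has at least half of full rank. So we can choose images of $a_i,b_i$ that give a homomorphism $\T\to A$ killing $\mathfrak r$ and $r_w$. Let $X$ be the regular representation, by $d\times d$ permutation matrices, of the image of $E$ in $GL_{12}(A)$. All the word equations hold. Every cycle of $X(v_0)$ has length $\ell$, so $X(v_0)-1$ has a square submatrix of size $d(1-1/\ell)$ that is invertible over $\Z$. Hence \eqref{eq:nontrivial} has an integer solution.

(b) For a unitary assignment $V$ and $r\in\T$, put $u^r=(V(x_{i,11}(r)))_{i\in I}$. We claim that one can compute $\alpha\le1/k_0$ and a finite set $\W\supseteq\W_{k_0}$ of trivial and extra words such that, in every $(\W,\alpha)$-block, each $u^r$ with $\deg r\le\deg r_w$ is good, and
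$$\dist(u^ru^{r'},u^{r+r'})\le\gamma,\qquad\dist(t*u^r,u^{tr})\le\gamma,\qquad\dist(u^{r_w},1)\le\gamma$$
for all $r,r'$ of such degree and all generators $t$.

Apart from the supremum in the definition of error, each of these finitely many conditions follows from explicit trivial or extra words. For the supremum, write $x_{i,11}(r)$ as a word $v$ in the letters of $\Theta_\Lambda$. Apply Lemma~\ref{lem:smooth} for $\Theta_\Lambda$, with its set $\R$ included in $\W$. It replaces a contraction $y$ by $y'$ with $\|y-y'\|_2\le7\sqrt{\partial_{\Theta_\Lambda}y}+\theta$ and $\partial_{\Theta_\Lambda}y'\le\theta^2$, where $\theta$ is as small as we wish. Then
$$\|[V(v),y]\|_2\le14\sqrt{\partial_{\Theta_\Lambda}y}+O(|v|\theta),$$
which proves the claim.

Let Lemma~\ref{lem:block} give $\R$ and $\epsilon$ for $\W,v_0,\alpha$. Choose $\eta\le1/(10\ell)$ with $\eta^2+8\eta\le\epsilon^2$. Apply Theorem~\ref{thm:unitary} with this $\eta$ to the words in $\W\cup\R$ and the words $v_0^j$, $j\le\ell$. Take $D$ at least as large as that theorem requires and at least the length of all these words. Take $\delta_w$ below both its threshold and $\eta$.

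Suppose $X$ is a $\delta_w$-solution, and let $U$ be the resulting unitary assignment. For $v\in\W\cup\R$, the matrix $U(v)-1$ has norm at most $2$, and all but a $2\eta$ fraction of its singular values are at most $\eta$. So $\|U(v)-1\|_2\le\epsilon$.

By \eqref{eq:nontrivial}, $\rk(X(v_0)-1)\ge(1-\delta_w)/2$. Since $v_0^\ell$ is trivial, it follows that $\rk\sum_{j<\ell}X(v_0)^j\le1/2+2\delta_w$. Hence $\|\sum_{j<\ell}U(v_0)^j\xi\|\le\|\xi\|$ on a subspace with at least a third of the full dimension. On that subspace, $\|(U(v_0)-1)\xi\|\ge(2/\ell)\|\xi\|$. Thus $\|U(v_0)-1\|_2\ge1/\ell$.

Lemma~\ref{lem:block} now gives a $(\W,\alpha)$-block, and Theorem~\ref{thm:module} gives a finite $\T$-module on which $J$ acts. The class $e=[u^1]$ is non-zero, because $\dist(u^1,1)\ge1/(2\ell)>\gamma$. By induction on monomials and sums, $[u^r]=re$ whenever $\deg r\le\deg r_w$. So $r_we=0$, that is,
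$$e=a_1(w-1)b_1e+a_2(w-1)b_2e .$$
Therefore $w$ acts non-trivially on a finite module, and so it survives.
\end{proof}

Our main result follows by converting these systems into networks.

\begin{theorem}\label{thm:main}
Fix $\epsilon\in(0,1)$. No algorithm distinguishes between
\begin{itemize}
\item[(a)] networks $\N$ with a rate-one linear solution over $\Z$, and with linear capacity $1$ over every field and every finite ring, and
\item[(b)] networks $\N$ with $\Czero(\N)\le\epsilon$,
\end{itemize}
even when one of the two is promised to hold. In particular, no algorithm approximates the linear capacity over $\mathbb Q$, $\mathbb R$, or $\C$ within any constant factor.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:network} to $\Sy_w$ and $\delta_w$, with a positive rational number at most $\epsilon$. The resulting network $\N_w$ satisfies (a) if $w$ survives and (b) otherwise. The result follows from Theorem~\ref{thm:slob}.
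\end{proof}

Theorem~\ref{thm:main} applies to every quantity lying between $\mathcal C_{lin}(\N,\Z)$ and $\Czero(\N)$. One example is the supremum of $k/n$ over the pairs for which $\N$ has a $(k,n)$ linear solution over every finite ring. The theorem also limits both of the usual ways of studying linear capacity.

\begin{corollary}
Fix a rational $\epsilon\in(0,1)$.
\begin{itemize}
\item[(a)] Among networks with $\Czero(\N)=1$, the least block size of a complex linear solution of rate above $\epsilon$ is not bounded by any computable function of $\N$.
\item[(b)] Suppose an algorithm, given $\N$, lists valid upper bounds on $\Czero(\N)$. Then there is a network with $\Czero(\N)\le\epsilon$ for which every listed bound is at least $1$.
\end{itemize}
\end{corollary}
\begin{proof}
For fixed $(k,n)$, linear solvability over $\C$ is decidable. So a bound as in (a) would decide which words survive. If (b) failed, the words that do not survive could be enumerated. The surviving words can also be enumerated, by listing finite quotients. Both conclusions contradict Theorem~\ref{thm:slob}.
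\end{proof}

\subsection{Comparing Characteristic Zero with Finite Rings}

The last theorem shows that $\Czero(\N)$ need not be the limit of the linear capacities in large characteristics. It uses only Theorems~\ref{thm:network} and \ref{thm:unitary}.

\begin{theorem}\label{thm:limit}
For every $\epsilon>0$, some network has a rate-one linear solution over every finite ring and satisfies $\Czero(\N)\le\epsilon$.
\end{theorem}
\begin{proof}
Let $\T$ have generators $x,\bar x,y,\bar y$. By Whitehead's lemma, there is a word $z$ in the letters that becomes the scalar matrix $xyx^{-1}y^{-1}$ whenever $\T$ is mapped to a ring in which $\bar x=x^{-1}$ and $\bar y=y^{-1}$. Take $D$ and $\delta\le1/10$ from Theorem~\ref{thm:unitary} for $\W=\{z,z^2\}$ and $\eta=1/10$. Let $\Sy$ consist of $X(v)=1$ for trivial words of length at most $D$, together with
$$X(z)^2-3X(z)+1=0 .$$
For any unitary $u$, all singular values of $u^2-3u+1$ are at least $1$. A $\delta$-solution would write such a matrix as a matrix of norm at most $0.4$ plus one with $\rk\le0.3$. So there is no $\delta$-solution.

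Now let $m\ge2$. The companion matrix $M$ of $t^2-3t+1$ has some finite order $n$ in $GL_2(\Z_m)$. Map $\T$ to the group algebra over $\F_\ell$ of the Heisenberg group modulo $n$, sending $x,y$ to its standard generators and $\bar x,\bar y$ to their inverses. The image of $E$ is a finite group in which $z$ is central of order $n$. Induce the representation $z\mapsto M$ from $\langle z\rangle$ to this group. Then $z$ acts by copies of $M$, so we have a solution of $\Sy$ over $\Z_m$. Every finite ring contains some $\Z_m$ in its center, so Theorem~\ref{thm:network} gives the required network.
\end{proof}

For this network and any fixed block size, the best linear rate in characteristic $p$ is at most $\epsilon$ for all large $p$. Yet the linear capacity is $1$ for every $p$.

\section{Concluding Remarks}

For finite fields, the characteristic determines the linear capacity \cite{CZ}. We have shown that the capacity in characteristic zero cannot be approximated by any algorithm. The same is true of the best rate of a linear code that serves all finite rings with one block size. Codes whose block size depends on the characteristic can be better by an arbitrarily large factor.

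It remains open whether the linear capacity over a fixed finite field can be approximated. The networks in Theorem~\ref{thm:main}(a) are solvable over every field, so only the converse is missing. That converse relies on Theorem~\ref{thm:unitary}, and we know of no substitute for it in positive characteristic.

\end{document}
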